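\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Diff}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\less}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\title[Optimal regularity in Arnold's theorem]{Optimal regularity in Arnold's theorem on families of circle diffeomorphisms}
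\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If a circle diffeomorphism $f$ is analytic (Arnold) or $C^3$ (Herman) and close to a rotation, then for most $t$ the map $f+t$ is differentiably conjugate to an irrational rotation. We prove that this theorem holds in the Sobolev class $H^s$ if and only if $s>3/2$. It holds in $C^r$ for every $r>3/2$, although Denjoy's theorem is false for $r<2$, and it fails for every $r<3/2$. At the critical exponent, a generic family is mode locked for almost every parameter.
\end{abstract}

\maketitle

\section{Introduction and statements}\label{intro}

Let $f$ be an orientation preserving $C^1$ diffeomorphism of the circle $\T=\R/\Z$, identified with one of its lifts to $\R$. Consider the family
$$f_t:=f+t,\qquad t\in[0,1].$$
The rotation number $\rho(t)$ of $f_t$ is continuous and non-decreasing, and $\rho(1)=\rho(0)+1$. A parameter $t$ is called \emph{mode locked} if $\rho(t)$ is rational. We study the Lebesgue measure $\abs{\,\cdot\,}$ of the two sets
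\begin{align*}
\Irr(f)&:=\{t \colon \rho(t) \text{ is irrational}\},\\
\Lin(f)&:=\{t\in\Irr(f)\colon f_t \text{ is $C^1$ conjugate to a rotation}\}.
\end{align*}

The second set can be described by means of Birkhoff sums. For an observable $\phi$ on $\T$ write
$$\phi^{(n)}_t:=\phi+\phi\circ f_t+\ldots+\phi\circ f_t^{n-1}.$$
If $g:=\log f'$, then $g^{(n)}_t=\log (f_t^n)'$. A parameter $t\in \Irr(f)$ belongs to $\Lin(f)$ exactly when these sums are uniformly bounded (see~\cite[Chapter IV]{Herman79}). In particular, $\Lin(f)$ is a Borel set.

\medskip

Arnold~\cite{Arnold} proved that $\abs{\Lin(f)}\to1$ as $f$ tends to the identity in an analytic norm. Herman~\cite{Herman77} extended this theorem to the class $C^3$, and showed that $\abs{\Irr(f)}>0$ for every $C^3$ diffeomorphism. Tsujii~\cite{Tsujii} proved that in this class $\rho(t)$ is of Roth type for almost every $t\in\Irr(f)$. Together with the linearization theorem of Herman and Yoccoz~\cite{Herman79,Yoccoz}, these results give the following statement, which we will use.
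\begin{equation}\label{smooth case}
\parbox{0.84\textwidth}{\emph{If $f$ is $C^\infty$, then $\abs{\Irr(f)}>0$, and for almost every $t\in\Irr(f)$ the map $f_t$ is $C^2$ conjugate to a rotation.}}
\end{equation}
By contrast, almost every parameter is mode locked if $f$ has a critical point (\'Swi\k{a}tek~\cite{Swiatek}) or a break (Khanin and Vul~\cite{KhaninVul}). The graph of $\rho$ is then called a \emph{complete} devil's staircase.

\medskip

How much regularity does Arnold's theorem need? For a given typical rotation number, differentiable linearization is known in the class $C^{2+\ep}$ (see~\cite{KO1,SinaiKhanin,KhaninTeplinsky}), and absolutely continuous linearization is known when $f'$ is absolutely continuous and $f''\in L^p$ for some $p>1$ (see~\cite{KO2}). No theorem of this type can go below two derivatives: for every $r<2$ and \emph{every} irrational rotation number there is a $C^r$ diffeomorphism with a wandering interval (see~\cite[Chapter X]{Herman79}). To our knowledge, Arnold's theorem has not been established in any class $C^r$ with $r<2$. For the irregularity of $\rho$ in generic $C^1$ families, see~\cite{Lang}.

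There is nevertheless some room, because $f$ is fixed before $t$ is chosen. To first order in $f-\id$, the interval $\rho^{-1}(p/q)$ is created by the Fourier modes of $f-\id$ whose frequencies are multiples of $q$. In this approximation, the total length of these intervals is at most a multiple of $\sum_k\abs{k}\,\lvert\widehat{(f-\id)}(k)\rvert$, which is finite as soon as $f$ has more than $3/2$ derivatives in $L^2$. We show that $3/2$ is the true threshold.

\begin{definition}
For a function $\phi$ on $\T$ let $\norm{\phi}_s^2:=\sum_{k\in\Z}\abs{k}^{2s}\lvert\widehat\phi(k)\rvert^2$. For $s>3/2$, we denote by $\Diff^s$ the set of $C^1$ diffeomorphisms $f$ with $f-\id\in H^s(\T)$, endowed with the $H^s$ topology. We denote by $\Diff^{\rm crit}$ the set of $C^1$ diffeomorphisms $f$ with
$$f-\id\in H^{3/2}(\T)\cap\bigcap_{r<3/2}C^r(\T),$$
endowed with the topology defined by all of these norms.
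\end{definition}

Both are open subsets of Fr\'echet spaces, hence Baire spaces, and the $C^\infty$ diffeomorphisms are dense in both.

\begin{theorem}\label{thm main}
Let $s>3/2$. There are $\ga>0$ and $C<\infty$, depending only on $s$, such that the following hold for every $f\in\Diff^s$.
\begin{enumerate}[(i)]
\item $\abs{\Lin(f)}\ge 1-C\norm{f-\id}_s^{\ga}$.
\item If $\tilde f\to f$ in $\Diff^s$, then $\lvert\Lin(f)\setminus\Lin(\tilde f)\rvert\to0$.
\item For almost every $t\in\Lin(f)$ the conjugacy is of class $C^{1+\ga}$.
\end{enumerate}
\end{theorem}

Item (ii) does not require $f$ to be close to a rotation, and it has a global consequence.

\begin{corollary}\label{cor generic}
Let $s>3/2$. The set of $f\in\Diff^s$ with $\abs{\Lin(f)}>0$ is open and dense. For $f$ in a residual subset of $\Diff^s$ and for almost every $t$, the map $f_t$ either has a periodic orbit or is $C^{1+\ga}$ conjugate to an irrational rotation.
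\end{corollary}

At the critical exponent the typical behavior is the opposite one.

\begin{theorem}\label{thm critical}
For $f$ in a residual subset of $\Diff^{\rm crit}$ we have $\abs{\Irr(f)}=0$. In particular, there are diffeomorphisms with a complete devil's staircase which converge to the identity in $H^{3/2}$ and in $C^r$ for every $r<3/2$.
\end{theorem}

\begin{remark}
Thus Arnold's theorem holds in $H^s$ if and only if $s>3/2$. Since $C^r$ embeds in $H^s$ for $s<r$, it holds in $C^r$ for $r>3/2$, and it fails in $C^r$ for $r<3/2$.
\end{remark}

For smooth maps, the sums $g_t^{(n)}$ are controlled by the Denjoy--Koksma inequality, which gives a uniform bound when $g$ has bounded variation. We replace it with an estimate in the mean over $t$. When $f$ is a rotation, Parseval's identity gives $\int_0^1\lVert\phi_t^{(n)}\rVert_s^2\,dt=n\norm{\phi}_s^2$ for every $s$. For $s=1/2$, this square root cancellation survives for an \emph{arbitrary} diffeomorphism.

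\begin{theorem}\label{thm mean square}
Let $f$ be any orientation preserving $C^1$ diffeomorphism of $\T$ and let $\phi\in H^{1/2}(\T)$. Then for all $n\ge1$,
$$\int_0^1 \big\|\phi_t^{(n)}\big\|_{1/2}^2\; e^{-4\norm{\log (f_t^n)'}_\infty}\,dt\le 4\,n\,\norm{\phi}_{1/2}^2 .$$
\end{theorem}

Several known ideas enter the proofs. Theorem~\ref{thm mean square} uses the symplectic action of circle maps on $H^{1/2}$ (Nag and Sullivan~\cite{NagSullivan}). It also uses complex values of $t$, as in Arnold's complex rotation numbers (see~\cite{BuffGoncharuk}), and the mean value property, as in the Herman--Avila--Bochi formula~\cite{AvilaBochi}. To derive Theorem~\ref{thm main}, we cut the observable at a frequency which is a power of the length of the Birkhoff sum, as is done for toral maps in~\cite{KLM}. The two pieces are estimated through the distortion of cross-ratios, for which see~\cite{KhaninTeplinsky,HuSullivan}.

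\medskip

Section~\ref{sec mean square} contains the proof of Theorem~\ref{thm mean square}. In Section~\ref{sec supercritical} we obtain Theorem~\ref{thm main} and its corollary by an induction on the time scale. Theorem~\ref{thm critical} is proved in Section~\ref{sec critical}, by adding random perturbations at a lacunary sequence of scales.

\section{The main tool: a mean square estimate for Birkhoff sums}\label{sec mean square}

\subsection*{Composition operators on $H^{1/2}$}
Let $\HH$ be the Hilbert space of complex valued $H^{1/2}$ functions on $\T$ modulo constants, with norm $\norm{\cdot}=\norm{\cdot}_{1/2}$. By Parseval's identity,
$$\norm{u}^2=\frac14\int_\T\int_\T\frac{\abs{u(x)-u(y)}^2}{\sin^2\pi(x-y)}\,dx\,dy .$$
A change of variables shows that for every $C^1$ diffeomorphism $F$,
\begin{equation}\label{composition}
\norm{u\circ F}^2\le e^{4\norm{\log F'}_\infty}\norm{u}^2 .
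\end{equation}

Write $u=u^++u^-$ for the splitting $\HH=\HH^+\oplus\HH^-$ into positive and negative frequencies, and let $Ju:=u^+-u^-$. If $u$ is $C^1$, then
$$\norm{u^+}^2-\norm{u^-}^2=\frac1{2\pi i}\int_\T\bar u\,du ,$$
and the integral does not depend on the parametrization of the circle. By density, the bounded invertible operator $Vu:=u\circ f$ preserves the left hand side. That is, $V^*JV=J$.

\begin{lemma}\label{lem scattering}
Let $\phi\in\HH$. There are a linear isometry $U$ of $\HH$ and a vector $v\in\HH$ with $\norm{v}^2\le2\norm{\phi}^2$ such that for all $u,w\in\HH$,
$$w\circ f=u+\phi\quad\Longleftrightarrow\quad u^++w^-=U(w^++u^-)+v .$$
\end{lemma}

\begin{proof}
For $w\in\HH^-$ we have $\norm{(Vw)^-}^2=\norm{w}^2+\norm{(Vw)^+}^2$. So the operator $w\mapsto(Vw)^-$ on $\HH^-$ is bounded below. Since $V^*=JV^{-1}J$, its adjoint is $w\mapsto(V^{-1}w)^-$, which is bounded below for the same reason. Hence it is invertible.

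It follows that the equation $Vw=u+\phi$ has exactly one solution with prescribed $w^+$ and $u^-$. This solution depends linearly on $(w^++u^-,\phi)$, which defines $U$ and $v$. If $\phi=0$, then $\norm{w^+}^2-\norm{w^-}^2=\norm{u^+}^2-\norm{u^-}^2$, so $U$ is an isometry. If $w^+=u^-=0$, then $\norm{u^++\phi^+}^2+\norm{w^-}^2=\norm{\phi^-}^2$. Therefore $\norm{v}\le\norm{\phi^+}+\norm{\phi^-}\le\sqrt2\norm{\phi}$.
\end{proof}

\subsection*{Complex parameters}
The idea is to solve the chain of equations $u_{j+1}\circ f_t=u_j+\phi$, for $0\le j<n$, with boundary conditions $u_0\in\HH^+$ and $u_n\in\HH^-$. This problem extends holomorphically in $z=e^{2\pi it}$ to the unit disk, and it decouples at $z=0$.

\begin{proof}[Proof of Theorem~\ref{thm mean square}]
For $\abs z<1$ let $Z$ be the operator on $\HH$ which multiplies the $k$-th Fourier coefficient by $z^{\abs k}$. For $X=(X_0,\ldots,X_{n-1})\in\HH^n$ put
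$$(T_zX)_j:=ZX_{j+1}^++ZX_{j-1}^-,\qquad\text{where } X_{-1}=X_n=0 .$$
The operator $T_z$ is holomorphic in $z$ and has norm at most $\abs z$. Let $U$ act on each component of $\HH^n$ and let $\mathbf v:=(v,\ldots,v)$. The equation
$$X=UT_zX+\mathbf v$$
has a unique solution $X(z)$. It is holomorphic in $z$, and $X(0)=\mathbf v$. Since $U$ is an isometry, the non-negative function
$$\Phi(z):=\norm{X}^2-\norm{T_zX}^2=\norm X^2-\norm{X-\mathbf v}^2=2\,\Re\langle X(z),\mathbf v\rangle-\norm{\mathbf v}^2$$
is harmonic, with $\Phi(0)=n\norm v^2$. Let $\Phi_*(t):=\liminf_{k\to\infty}\Phi\big((1-\frac1k)e^{2\pi it}\big)$. By the mean value property and Fatou's lemma,
\begin{equation}\label{Fatou}
\int_0^1\Phi_*(t)\,dt\le2n\norm\phi^2 .
\end{equation}

Set $u_j:=X_j^++ZX_{j-1}^-$ and $w_j:=ZX_{j+1}^++X_j^-$ for $0\le j<n$. By Lemma~\ref{lem scattering}, $w_j\circ f=u_j+\phi$. For $1\le j<n$ we have
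\begin{equation}\label{coupling}
w_{j-1}^+=Zu_j^+\quad\text{and}\quad u_j^-=Zw_{j-1}^- .
\end{equation}
Moreover,
$$\Phi=\norm{u_0}^2+\norm{w_{n-1}}^2+\sum_{j=1}^{n-1}\Big(\|u_j^+\|^2-\|w_{j-1}^+\|^2\Big)+\sum_{j=1}^{n-1}\Big(\|w_{j-1}^-\|^2-\|u_j^-\|^2\Big),$$
where every bracket is non-negative. Consequently,
$$\norm{u_0}^2+\norm{w_{n-1}}^2\le\Phi\quad\text{and}\quad\norm{u_j}^2\le\norm{w_{j-1}}^2+\Phi .$$

Fix $t$ with $\Phi_*(t)<\infty$, and let $z\to e^{2\pi it}$ along a sequence on which $\Phi\to\Phi_*(t)$. Since $w_j=V^{-1}(u_j+\phi)$, induction on $j$ shows that all $u_j$ and $w_j$ stay bounded. We pass to weak limits along a subsequence and keep the same notation. Comparing Fourier coefficients, \eqref{coupling} becomes $w_{j-1}(x)=u_j(x+t)$, and we define $u_n$ by the same formula. Then $u_{j+1}\circ f_t=u_j+\phi$ for $0\le j<n$, whence
$$\phi_t^{(n)}=u_n\circ f_t^n-u_0\ \text{ in }\HH,\qquad\text{with}\quad\norm{u_0}^2+\norm{u_n}^2\le\Phi_*(t).$$
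By~\eqref{composition}, $\|\phi_t^{(n)}\|^2\le2e^{4\norm{\log(f_t^n)'}_\infty}\Phi_*(t)$. The theorem now follows from~\eqref{Fatou}.
\end{proof}

\section{The supercritical case}\label{sec supercritical}

It is enough to prove Theorem~\ref{thm main} for $s=\frac32+\ep$ with $0<\ep\le\frac14$. We set
$$\ga:=\ep/100 .$$

\subsection*{Rotation number and displacement}
If a lift has positive rotation number, then it moves every point to the right. The next lemma uses only this fact, so it applies to rational rotation numbers as well.

\begin{lemma}\label{lem displacement}
Let $F$ be a circle diffeomorphism with rotation number $\rho$, and let $0<\sigma\le1$. Assume that $(F^j)'\ge e^{-M}$ for $0\le j<q$ and that $\dist(j\rho,\Z)\ge\sigma$ for $0<j<q$. If $d,b\in\Z$ and $\abs{d\rho-b}\le\theta$, then
$$\abs{F^d(x)-b-x}\le\frac{e^M}{q}\Big(1+\frac\theta\sigma\Big)\quad\text{for all } x\in\R .$$
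\end{lemma}

\begin{proof}
Let $I$ be the interval with endpoints $x$ and $F^d(x)-b$. Consider the intervals $F^i(I)+a$, where $0\le i<q$ and $a\in\Z$. If $(i\rho+a)-(j\rho+a')>\theta$, then by the fact above, both endpoints of $F^i(I)+a$ lie to the right of both endpoints of $F^j(I)+a'$. The numbers $i\rho+a$ are $\sigma$-separated, so no point belongs to more than $1+\theta/\sigma$ of these intervals. Hence $qe^{-M}\abs I\le\sum_{i<q}\abs{F^i(I)}\le1+\theta/\sigma$.
\end{proof}

\subsection*{Oscillation of Sobolev functions}
We write $\osc(u,I):=\sup_Iu-\inf_Iu$.

\begin{lemma}\label{lem oscillation}
Let $u\colon\T\to\R$ be continuous. Let $\mathcal I$ be a finite family of arcs of length at most $\ell\le\frac12$, which covers each point at most $\Lambda$ times. Then, with implicit constants depending only on $\ep$:
\begin{enumerate}[(i)]
\item $\sum_{I\in\mathcal I}\osc(u,I)^2\less\Lambda\,\ell^{2\ep}\norm u_{1/2+\ep}^2$. In particular, $u$ is $\ep$-H\"older with constant $\less\norm u_{1/2+\ep}$.
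\item If $u$ is $\ep$-H\"older with constant at most $N^2$, where $N\ge2$, then
$$\sum_{I\in\mathcal I}\osc(u,I)^2\less\Lambda\,(\log N)^2\norm u_{1/2}^2+N^{-4}\,\#\mathcal I .$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $\alpha\in\{0,\ep\}$ let
$$e_\alpha(I):=\int_I\int_I\frac{\abs{u(x)-u(y)}^2}{\abs{x-y}^{2+2\alpha}}\,dx\,dy,\qquad\text{so that}\quad\sum_{I\in\mathcal I}e_\alpha(I)\less\Lambda\norm u_{1/2+\alpha}^2 .$$
Given $x\in I$, let $I=I^0\supset I^1\supset\ldots$ be successive halves containing $x$. By the Cauchy--Schwarz inequality, the averages of $u$ over $I^k$ and $I^{k+1}$ differ by at most $\sqrt2\,\lvert I^k\rvert^\alpha e_\alpha(I)^{1/2}$. Summing over all $k$ with $\alpha=\ep$ gives (i). For (ii) take $\alpha=0$ and stop at the first $k$ with $2^{-k\ep}\le N^{-4}$. Then $k\less\log N$, and the average over $I^k$ is within $N^{-2}$ of $u(x)$.
\end{proof}

\subsection*{Doubling the time scale}
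Let $f\in\Diff^s$ and $g=\log f'$. The double integral expression of the norm gives $\norm g_{1/2+\ep}\less\norm{f-\id}_s/\min f'$. Fix numbers $B\ge\norm g_{1/2+\ep}$ and $M\ge1$. For the remainder of this section, implicit constants and the meaning of ``$N$ large'' depend only on $\ep$, $B$ and $M$. We abbreviate $c_n:=\log(f_t^n)'$ for $n\in\Z$, and let
$$G_N:=\{t\in[0,1]\colon\norm{c_n}_\infty\le M\ \text{ for all }\ 0\le n\le N\}.$$

\begin{proposition}\label{prop doubling}
Let $N$ be a large power of $2$. There is a set $Y_N$ with $\abs{Y_N}\less N^{-\ga}$ such that for every $t\in G_N\setminus Y_N$ the following hold.
\begin{enumerate}[(i)]
\item $\dist(q\rho(t),\Z)>1/N$ for all $1\le q\le N^{1-\ga}$.
\item $\abs{c_n(x)-c_n(x')}\less N^{-4\ga}$ whenever $0\le n\le N$ and $\abs{x-x'}\le1/N$.
\item For every $0\le n\le2N$ there is $0\le n'\le N$ with $\norm{c_n-c_{n'}}_\infty\less N^{-\ga}$.
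\end{enumerate}
\end{proposition}

\begin{proof}
Set
$$Q:=\lfloor N^{1-\ga}\rfloor,\qquad\ell:=N^{4\ga-1},\qquad K:=N^{1/4}.$$
Let $g_K$ be the partial sum of the Fourier series of $g$ over $\abs k\le K$, and write
$$g=g_K+K^{-\ep}\chi .$$
Since $\sum_{k\ne0}\lvert\widehat g(k)\rvert\less1$, we have
\begin{equation}\label{splitting}
\norm{g_K''}_\infty\less K^2,\qquad\norm\chi_{1/2}\le B,\qquad\norm\chi_{1/2+\ep}\le K^\ep B .
\end{equation}
By the chain rule, if $t\in G_N$ then $\norm{c_j}_\infty\le2M$ for all $\abs j\le2N$. We use this throughout.

\smallskip

\emph{Step 1: the excluded parameters.} Suppose that (i) fails for some $t\in G_N$. Then $\abs{q\rho-p}\le1/N$ for a reduced fraction $p/q$ with $q\le Q$, where $\rho=\rho(t)$. For $0<j<q$ we have $\dist(j\rho,\Z)\ge\frac1q-\frac1N\ge\frac1{2q}$. Let $k:=\lfloor N/q\rfloor$ and $d:=kq\in[N/2,N]$. Since $\abs{d\rho-kp}\le1/q$, Lemma~\ref{lem displacement} gives
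$$\abs{f_t^d(0)-kp}\le3e^M/q .$$
The derivative $\partial_tf_t^d(0)=\sum_{j<d}(f_t^j)'(f_t^{d-j}(0))$ is positive for all $t$, and it is at least $de^{-M}$ on $G_N$. So the fraction $p/q$ accounts for a set of parameters of measure $\less1/(qN)$. There are $\less q$ numerators for each $q$. Hence (i) fails on a subset of $G_N$ of measure $\less Q/N\le N^{-\ga}$.

Next, by Theorem~\ref{thm mean square} and Markov's inequality, the estimate
\begin{equation}\label{good parameter}
\sum_{m=1,2,4,\ldots,N}\frac1m\Big(\big\|g_t^{(m)}\big\|_{1/2}^2+\big\|\chi_t^{(m)}\big\|_{1/2}^2\Big)\le N^\ga\log N
\end{equation}
fails on a subset of $G_N$ of measure $\less N^{-\ga}$. Let $Y_N$ be the union of these two subsets. From now on fix $t\in G_N\setminus Y_N$ and write $F:=f_t$.

\smallskip

\emph{Step 2: the distribution of orbits.} By Dirichlet's theorem there is a reduced fraction $p/q$ with $q\le N$ and $\abs{q\rho-p}\le1/N$. By (i), $q>Q$. Lemma~\ref{lem displacement}, applied with $Q$ in place of $q$ and with $\sigma=1/N$, shows that for $d,b\in\Z$,
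\begin{equation}\label{small displacement}
\abs{d\rho-b}\le3/Q\quad\Longrightarrow\quad\abs{F^d(x)-b-x}\less N/Q^2\less N^{2\ga-1}\ \text{ for all } x .
\end{equation}
For $k\in\Z$ write $k/q=j_kp/q+a_k$ with integers $0\le j_k<q$ and $a_k$. Then $j_k\rho+a_k$ is within $1/q$ of $k/q$. So by~\eqref{small displacement}, consecutive terms of the sequence $F^{j_k}(x)+a_k$ are at distance $\less N^{2\ga-1}$. It follows that for every $x$,
\begin{equation}\label{dense}
\{F^j(x)\colon0\le j<q\}\ \text{ is $O(N^{2\ga-1})$-dense in }\T .
\end{equation}

Let $I=[x,y]$ be any interval with $\ell/2\le\abs I\le2\ell$, and let $I_j:=F^j(I)$. For $-N<j<2N$ these arcs have length comparable to $\ell$. We claim that they cover each point $\less N\ell=N^{4\ga}$ times.

Indeed, suppose that a point $\omega$ lies in $\Lambda$ of them. By~\eqref{dense}, every $z\in\T$ is within $O(\ell)$ of some $F^j(x)$ with $0\le j<N$. So there are $\Lambda$ values of $k\in(-2N,2N)$ for which $F^k(z)$ lies in a fixed arc $\Omega\ni\omega$ of length $O(\ell)$. Integrating in $z$, we get $\Lambda\le\sum_{\abs k<2N}\abs{F^{-k}(\Omega)}\less N\ell$.

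\smallskip

\emph{Step 3: a dyadic grid in time.} For a block of integers $\beta=[i,i+m)$ and an observable $\phi$, let $\phi_\beta:=\sum_{j\in\beta}\phi\circ F^j$. Thus $\osc(\phi_\beta,I)=\osc(\phi_t^{(m)},I_i)$. For an integer $-N<o\le0$, let $\mathcal B_o$ consist of the blocks $[o,o+N)$ and $[o+N,o+2N)$ and of all blocks obtained from them by repeated halving. Let
$$S_o:=\sum_{\beta\in\mathcal B_o}\big(\osc(g_\beta,I)^2+\osc(\chi_\beta,I)^2\big).$$
A given block of length $m$ belongs to $\mathcal B_o$ for at most $N/m$ values of $o$. Therefore
$$\frac1N\sum_oS_o\le\sum_{m=1,2,4,\ldots,N}\frac1m\sum_{-N<i<2N}\Big(\osc(g_t^{(m)},I_i)^2+\osc(\chi_t^{(m)},I_i)^2\Big).$$
By~\eqref{splitting}, the Birkhoff sums on the right are $\ep$-H\"older with constant $\less NK^\ep$, which is less than $N^2$ for $N$ large. By Lemma~\ref{lem oscillation}(ii), Step 2 and~\eqref{good parameter}, the right hand side is $\less N^{5\ga}(\log N)^3$. We fix $o$ such that $S_o\less N^{6\ga}$.

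\smallskip

\emph{Step 4: the distortion of cross-ratios.} For a diffeomorphism $h$ let
$$D(h,[x,y]):=2\log\frac{h(y)-h(x)}{y-x}-\log h'(x)-\log h'(y).$$
We will prove that
\begin{equation}\label{cross ratio}
\abs{D(F^n,I)}\less N^{-4\ga}\quad\text{for all } 0\le n\le N .
\end{equation}

Consider the probability measures $d\nu_j:=e^{c_j(z)}dz/\abs{I_j}$ on $I$ and the functionals
$$\mu_j(u):=2\int_Iu\,d\nu_j-u(x)-u(y).$$
They vanish on constants. Also, $\abs{\log(d\nu_j/d\nu_i)}\le\osc(c_j-c_i,I)\less1$, and $c_j-c_i=g_{[i,j)}$ for $i<j$. Hence
\begin{equation}\label{functionals}
\abs{\mu_j(u)}\le2\osc(u,I),\qquad\abs{\mu_j(u)-\mu_i(u)}\less\osc(g_{[i,j)},I)\,\osc(u,I).
\end{equation}

We have $D(F^n,I)=\sum_{j<n}D(F,I_j)$. The logarithm of the average of $e^g$ over $I_j$ differs from the average of $g$ over $I_j$ by $O(\osc(g,I_j)^2)$. Therefore
$$D(F^n,I)=O\Big(\sum_{j=0}^{n-1}\osc(g,I_j)^2\Big)+\sum_{j=0}^{n-1}\mu_j(g_K\circ F^j)+K^{-\ep}\sum_{j=0}^{n-1}\mu_j(\chi\circ F^j).$$
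By Lemma~\ref{lem oscillation}(i), the first term is $\less N^{4\ga}\ell^{2\ep}\le N^{-4\ga}$. By the error bound for the trapezoidal rule on $I_j$, the second is $\less NK^2\ell^2=N^{8\ga-1/2}\le N^{-4\ga}$.

For the third term we use the dyadic rearrangement familiar from Young integration. If $\beta=[i,i+m)\in\mathcal B_o$, then by induction on $m$,
$$\sum_{j\in\beta}\mu_j(\chi\circ F^j)=\mu_i(\chi_\beta)+\sum_{\substack{[a,a+2k)\in\mathcal B_o\\ [a,a+2k)\subset\beta}}(\mu_{a+k}-\mu_a)\big(\chi_{[a+k,a+2k)}\big).$$
By~\eqref{functionals} and the Cauchy--Schwarz inequality, this is $\less S_o^{1/2}+S_o\less N^{6\ga}$. The block $[0,n)$ is a disjoint union of $\less\log N$ members of $\mathcal B_o$, and $K^{-\ep}=N^{-25\ga}$. So the third term is $\less N^{-19\ga}\log N$, and~\eqref{cross ratio} follows.

\smallskip

\emph{Step 5: conclusion.} Let $\abs{x-x'}\le1/N$ and $y:=x+\ell$. For $0\le n\le N$,
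$$c_n(x)-c_n(x')=D(F^n,[x',y])-D(F^n,[x,y])+2\log\Big(\frac{F^n(y)-F^n(x)}{F^n(y)-F^n(x')}\cdot\frac{y-x'}{y-x}\Big).$$
Both fractions equal $1+O(1/(N\ell))=1+O(N^{-4\ga})$. Together with~\eqref{cross ratio}, this proves (ii).

By (ii), the functions $c_n$ with $0\le n\le N$ vary by $\less N^{-2\ga}$ over distances $\less N^{2\ga-1}$. Choose $x_0$ with $c_q(x_0)=0$, which is possible because $\int_\T e^{c_q}=1$. By~\eqref{small displacement}, for $0\le j<q$,
$$c_q(F^j(x_0))=c_j(F^q(x_0))-c_j(x_0)=O(N^{-2\ga}).$$
Then~\eqref{dense} gives $\norm{c_q}_\infty\less N^{-2\ga}$. Finally, write $n\le2N$ as $n=n'+aq$ with $0\le n'<q$. Since $a\le2N/Q\less N^\ga$, we get $\norm{c_n-c_{n'}}_\infty\le a\norm{c_q}_\infty\less N^{-\ga}$, which is (iii).
\end{proof}

Iterating this proposition turns a bound over a finite time into a linearization.

\begin{proposition}\label{prop iteration}
Let $N_0$ be a large power of $2$. Among the parameters $t$ such that $\norm{c_n}_\infty\le M-1$ for all $0\le n\le N_0$, those for which $f_t$ is not $C^{1+\ga}$ conjugate to an irrational rotation are contained in a set of measure $\less N_0^{-\ga}$.
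\end{proposition}

\begin{proof}
Below, $N$ runs over the powers of $2$ with $N\ge N_0$. The union of the sets $Y_N$ has measure $\less N_0^{-\ga}$. Take $t$ as in the statement and outside this union.

The errors in Proposition~\ref{prop doubling}(iii) have sum $\less N_0^{-\ga}$, which is less than $1$ for $N_0$ large. So by induction $t\in G_N$ for every $N$. By item (i) of that proposition, $\rho(t)$ is irrational. Repeated use of (iii) shows that for all $n\ge0$ and all $N$ there is $0\le n'\le N$ with $\norm{c_n-c_{n'}}_\infty\less N^{-\ga}$. In view of (ii), the sequence $\{c_n\}_{n\ge0}$ is bounded in $C^\ga(\T)$.

Following Herman, let $h_n:=\frac1n\sum_{j<n}(f_t^j-f_t^j(0))$. The derivatives $h_n'$ are bounded in $C^\ga(\T)$, and $h_n'\ge e^{-M}$. Moreover, $h_n\circ f_t-h_n=\frac1n(f_t^n-\id)\to\rho(t)$. A subsequence of $\{h_n\}$ thus converges to a $C^{1+\ga}$ diffeomorphism $h$ with $h\circ f_t=h+\rho(t)$.
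\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
For (i) we may assume that $\delta:=\norm{f-\id}_s$ is positive and small. Take $B=1$ and $M=2$. We have $\norm{c_n}_\infty\le n\norm g_\infty\less n\delta$. So Proposition~\ref{prop iteration} applies to all $t\in[0,1]$, with $N_0$ comparable to $1/\delta$.

For (ii) and (iii), let $A_M$ be the set of $t$ such that $\norm{\log(f_t^n)'}_\infty\le M-2$ for all $n\ge0$. These sets increase with $M$, and their union contains $\Lin(f)$. Fix $M$, and fix a number $B$ which is valid on a neighborhood of $f$. Given $N_0$, every $\tilde f$ close enough to $f$ satisfies $\|\log(\tilde f_t^n)'\|_\infty\le M-1$ for all $t\in A_M$ and $0\le n\le N_0$. By Proposition~\ref{prop iteration}, $\lvert A_M\setminus\Lin(\tilde f)\rvert\less N_0^{-\ga}$. Since $N_0$ and $M$ are arbitrarily large, (ii) follows. The same argument with $\tilde f=f$ gives (iii).
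\end{proof}

We need one more observation, which holds for all circle diffeomorphisms:
\begin{equation}\label{usc}
\lvert\Irr(\tilde f)\setminus\Irr(f)\rvert\to0\quad\text{as}\quad\tilde f\to f\ \text{ uniformly.}
\end{equation}
Indeed, if $\|\tilde f-f\|_\infty\le\tau$ then $f_{t-\tau}\le\tilde f_t\le f_{t+\tau}$. So an interior point of an interval $\rho^{-1}(p/q)$ remains mode locked for $\tau$ small. All but countably many mode locked parameters are such interior points, and~\eqref{usc} follows by dominated convergence.

\begin{proof}[Proof of Corollary~\ref{cor generic}]
On $\Diff^s$, the function $\abs{\Lin(f)}$ is lower semicontinuous by Theorem~\ref{thm main}(ii), and $\abs{\Irr(f)}$ is upper semicontinuous by~\eqref{usc}. So the conditions $\abs{\Lin(f)}>0$ and $\abs{\Irr(f)}-\abs{\Lin(f)}<1/k$ define open sets. By~\eqref{smooth case} these sets contain all $C^\infty$ diffeomorphisms, hence they are dense. It remains to intersect over $k$ and to apply Theorem~\ref{thm main}(iii).
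\end{proof}

\section{The critical case}\label{sec critical}

We show that a perturbation of size $\delta$ in $H^{3/2}$ can lock a proportion of order $\delta$ of the irrational parameters. Perturbations at very different scales are almost orthogonal. Hence $k$ of them have size only $\delta\sqrt k$, while their effect is of order $\delta k$.

\begin{proposition}\label{prop locking}
For every $L\ge1$ there are $c,\delta_0\in(0,1)$ with the following property. Let $f$ be a $C^\infty$ diffeomorphism with $1/L\le f'\le L$, and let $0<\delta\le\delta_0$. Then there are functions $\psi_m\in C^\infty(\T)$ such that
\begin{enumerate}[(i)]
\item $\norm{\psi_m}_{3/2}\le C_0\delta$, where $C_0$ is an absolute constant, and $\psi_m\to0$ in $C^r$ for every $r<3/2$;
\item $\abs{\Irr(f+\psi_m)}\le(1-c\delta)\abs{\Irr(f)}$ for all large $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $R\ge1$, let $A$ be the set of $t\in\Irr(f)$ for which there is a diffeomorphism $h_t$ with $h_t\circ f_t=h_t+\rho(t)$ and $h_t(0)=0$, such that $\log h_t'$ is bounded by $R$ and is $R$-Lipschitz. Such an $h_t$ is unique. By the Arzel\`a--Ascoli theorem, $A$ is closed in $\Irr(f)$ and $h_t$ depends continuously on $t\in A$ in the $C^1$ topology. By~\eqref{smooth case}, we can fix $R$ so that $\abs A\ge\frac12\abs{\Irr(f)}>0$.

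If $t\in A$ and $t'>t$, then $h_t\circ f_{t'}\ge h_t+\rho(t)+e^{-R}(t'-t)$, so $\rho(t')-\rho(t)\ge e^{-R}(t'-t)$. Thus the image under $\rho$ of the Lebesgue measure on $A$ is absolutely continuous.

Let $a:=1/(4R)$. We partition $A$ into finitely many measurable sets $A_\lambda$ such that
$$\lambda\le h_t'\le2\lambda\ \text{ on }[0,a]\quad\text{for all } t\in A_\lambda .$$
The perturbation will be supported in $[0,a]$, and this is what makes $c$ independent of $R$.

\smallskip

\emph{Step 1: the perturbation.} Fix a smooth function $b\colon\R\to[0,1]$ which is supported in $(0,1)$ and equals $1$ on $[\frac14,\frac34]$. Divide $[0,a]$ into $m$ \emph{cells} of length $w:=a/m$. Let $\xi_0,\ldots,\xi_{m-1}$ be independent uniform random signs, and define on $[0,1]$
$$\psi(x):=\frac{\delta w}{\sqrt m}\sum_{i=0}^{m-1}\xi_i\,b\Big(\frac xw-i\Big).$$
Up to absolute constants, $\norm\psi_1\less\delta w^{1/2}$, $\norm\psi_2\less\delta w^{-1/2}$, and the $C^r$ norm of $\psi$ is $\less\delta w^{1-r}m^{-1/2}$ for $r\le2$. Since $\norm\psi_{3/2}^2\le\norm\psi_1\norm\psi_2$, item (i) holds for every choice of signs.

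Fix $\lambda$ and put $\kappa:=\lambda w$. Let $0<\eta\le\frac1{100}$ be a constant, to be chosen in terms of $L$ only. Call $t\in A_\lambda$ \emph{resonant} if there is a reduced fraction $p/q$ with
\begin{equation}\label{resonant}
1000\,\kappa\le\frac1q\le2000\,\kappa\qquad\text{and}\qquad\Big|\rho(t)-\frac pq\Big|\le1000\,\eta\,\delta\kappa^2 .
\end{equation}
In this case $\abs{q\rho(t)-p}\le\eta\delta\kappa$. We will show that for $m$ large and $t$ resonant, the map $f_t+\psi$ has a periodic orbit with probability at least $\eta^2$. The symbols $O$ and $o$ below refer to $m\to\infty$, and they are uniform in $t\in A$ and in the signs.

\smallskip

\emph{Step 2: two starting points.} Fix a resonant $t$. We work in the coordinate $\theta=h_t(x)$, in which the cells have length between $\kappa$ and $2\kappa$. Since $h_t'\circ f_t=h_t'/f'$, the map $f_t+\psi$ becomes
$$F(\theta)=\theta+\rho(t)+\zeta(\theta)+O(m^{-3}),\qquad\text{where}\quad\zeta(\theta):=\frac{h_t'(x)}{f'(x)}\,\psi(x).$$
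We have $\abs\zeta\le2L\delta\kappa/\sqrt m$ everywhere. Call $w(i+[\frac38,\frac58])$ the \emph{core} of the $i$-th cell. If $\theta$ is within $\kappa/8$ of a core, then $\abs{\zeta(\theta)}\ge\delta\kappa/(L\sqrt m)$.

Consider a lattice $\theta_0+\frac1q\Z$ in $\T$. For $m$ large, at most $3m/1000$ of its points are within $\kappa/8$ of a cell. The number of its points in the cores, averaged over $\theta_0$, is at least $qm\kappa/4\ge m/8000$. Call $\theta_0$ \emph{good} if this number is at least $m/16000$. The good points then make up a proportion at least $1/48$ of $\R/\frac1q\Z$, that is, a set of measure greater than $6\kappa$. So there are two good points $\theta_0,\theta_0'$ whose lattices are at distance at least $3\kappa$ from each other.

To each of the $2q$ points of these two lattices we attach the cells lying within $\kappa/8$ of it. No cell is attached to two points.

\smallskip

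\emph{Step 3: two independent martingales.} For $0\le j\le q$ let
$$W_j:=\sum_{i<j}\zeta(F^i(\theta_0)),$$
stopped at the first time its absolute value exceeds $\kappa/16$. Note that $q=O(m)$ and that $\kappa$ is a fixed multiple of $1/m$. Hence up to the stopping time,
\begin{equation}\label{deviation}
\abs{F^j(\theta_0)-\theta_0-jp/q-W_j}\le\eta\delta\kappa+o(\kappa).
\end{equation}
So before stopping, $F^j(\theta_0)$ is within $\kappa/8$ of the lattice point $\theta_0+jp/q$. The next increment is therefore either zero, or a quantity determined by the past times the sign of a cell attached to that lattice point. The lattice points with $0\le j<q$ are distinct in $\T$, so this sign has not been used before. Thus $\{W_j\}$ is a martingale. It depends only on the signs attached to the lattice of $\theta_0$, so it is independent of the martingale $\{W_j'\}$ defined in the same way from $\theta_0'$.

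At most $m$ increments are nonzero, and each is bounded by $2L\delta\kappa/\sqrt m$. Consequently $\E W_q^2\le4L^2(\delta\kappa)^2$ and, by Burkholder's inequality, $\E W_q^4\less L^4(\delta\kappa)^4$. By Chebyshev's inequality, stopping occurs with probability at most $1024L^2\delta^2$, which is at most $\frac12$ if $\delta_0$ is small. If stopping does not occur, then at least $m/16000$ increments have size at least $\delta\kappa/(L\sqrt m)$, because $\theta_0$ is good. Hence
$$\E W_q^2\ge\frac{(\delta\kappa)^2}{32000\,L^2}.$$
By H\"older's inequality, $\E\abs{W_q}\ge(\E W_q^2)^{3/2}(\E W_q^4)^{-1/2}$. Since $\E W_q=0$, the positive and negative parts of $W_q$ both have mean $\frac12\E\abs{W_q}$. Applying the Paley--Zygmund inequality to them, we find $\eta=\eta(L)\le\frac1{100}$ such that each of the events $W_q\ge2\eta\delta\kappa$ and $W_q\le-2\eta\delta\kappa$ has probability at least $2\eta$. The same holds for $W_q'$. We decrease $\delta_0$ so that $1024L^2\delta_0^2\le\eta$.

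By independence, with probability at least $\eta^2$ neither martingale is stopped, $W_q\ge2\eta\delta\kappa$ and $W_q'\le-2\eta\delta\kappa$. By~\eqref{deviation}, the function $F^q(\theta)-\theta-p$ is then positive at $\theta_0$ and negative at $\theta_0'$. So $F$ has a periodic orbit.

\smallskip

\emph{Step 4: the measure of the resonant parameters.} The intervals for $\rho(t)$ in~\eqref{resonant} are pairwise disjoint. By the equidistribution of Farey fractions, the number of their centers in any fixed interval $\Delta$ is asymptotic to $\frac9{4\pi^2}(1000\kappa)^{-2}\abs\Delta$. So the indicator function of their union converges weak-$*$ in $L^\infty$ to $c_1\eta\delta$, where $c_1>0$ is an absolute constant. By the absolute continuity noted above, the measure of the resonant part of $A_\lambda$ tends to $c_1\eta\delta\abs{A_\lambda}$.

Summing over $\lambda$ and using Fubini's theorem, we get for $m$ large
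$$\E\abs{A\setminus\Irr(f+\psi)}\ge\tfrac12c_1\eta^3\delta\abs A\ge\tfrac14c_1\eta^3\delta\abs{\Irr(f)}.$$
Let $\psi_m$ be a realization of $\psi$ for which this measure is at least its mean. By~\eqref{usc}, item (ii) holds with $c:=\frac18c_1\eta^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm critical}]
Let $\tau>0$. By~\eqref{usc}, the set $\{f\colon\abs{\Irr(f)}<\tau\}$ is open in $\Diff^{\rm crit}$. By Baire's theorem, it suffices to show that its closure contains every $C^\infty$ diffeomorphism $f$.

Choose $L$ with $2/L\le f'\le L/2$. Let $\delta$ be small and $k:=\lceil\delta^{-3/2}\rceil$. We apply Proposition~\ref{prop locking} $k$ times in succession, each time to the diffeomorphism obtained so far. By item (i), $\psi_m\to0$ weakly in $H^{3/2}$. So at each step we can take $m$ so large that item (ii) holds, the $C^{3/2-\delta}$ norm of $\psi_m$ is at most $\delta/k$, and the $H^{3/2}$ inner product of $\psi_m$ with the sum of the earlier perturbations is at most $\delta^2$. All derivatives then stay in $[1/L,L]$.

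The total perturbation $\Psi$ satisfies
$$\norm\Psi_{C^{3/2-\delta}}\le\delta,\qquad\norm\Psi_{3/2}^2\le(C_0^2+2)\,k\delta^2,\qquad\abs{\Irr(f+\Psi)}\le(1-c\delta)^k .$$
All three bounds tend to $0$ as $\delta\to0$, which completes the proof.
\end{proof}

\begin{remark}
Two questions are left open. First, the threshold is exact in the Sobolev scale, but in the H\"older scale our theorems do not cover the single class $C^{3/2}$. Second, far from the rotations, Corollary~\ref{cor generic} concerns generic diffeomorphisms. We do not know whether its conclusions hold for every $f\in\Diff^s$ when $3/2<s<2$.
\end{remark}

\end{document}
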